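\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Pro}{\mathbf P}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Bsix}{\mathrm{BGL}\langle6\rangle}
\newcommand{\Msix}{\mathrm{MGL}\langle6\rangle}
\newcommand{\BUsix}{\mathrm{BU}\langle6\rangle}
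\newcommand{\tp}{\mathrm{top}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title{Wilson spaces and the theorem of the cube\\ over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algebraic versions of theorems of Wilson and of Ando, Hopkins and Strickland
are proved over an arbitrary field, with no prime inverted. All the infinite
loop spaces $\Omega^\infty\Sigma^{2n,n}\MGL$ have pure Tate motives, which is
Hopkins' Wilson space hypothesis. Wilson's unstable splitting holds in the same
range as in topology. Let $\Msix$ be the Thom spectrum over the fibre of the
second Chern class on $\mathrm{BSL}$. Then the monoid homomorphisms from $\Msix$
to an oriented commutative ring spectrum $E$ correspond bijectively to the
cubical structures on the formal group of $E$.
\end{abstract}

\section{Introduction}

Wilson \cite{W} discovered that the spaces $\Omega^\infty\Sigma^{2n}\MU$ have
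torsion free homology, concentrated in even degrees. He also showed that, locally
at a prime, they split off loop spaces of truncated Brown--Peterson spectra,
although no such splitting exists stably. The $5$-connected cover $\BUsix$ of
$\mathrm{BU}$ is, at each prime, a retract of this kind. Ando, Hopkins and
Strickland \cite{AHS} described its homology in terms of cubical structures.
They deduced that every elliptic spectrum has a canonical
$\MU\langle6\rangle$-orientation, which refines the Witten genus.

The motivic counterpart of a space with even cells is a space with a
\emph{pure Tate} motive, that is, a direct sum of motives $\Z(j)[2j]$.
Hopkins' \emph{Wilson space hypothesis} predicts that the spaces
\[ W_n=\Omega^\infty\Sigma^{2n,n}\MGL \]
have this property. It arose in the study of algebraic vector bundles on cellular
varieties. We prove it over every field, together with the counterparts of the
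other two results.

\begin{thm}\label{intro}
Let $k$ be a field.
\begin{enumerate}
\item For every integer $n$ the integral motive of $W_n$ is pure Tate.
\item Let $\ell$ be a prime, possibly the characteristic of $k$. If
$1\le n\le 1+\ell+\dots+\ell^m$, then
$\Omega^\infty\Sigma^{2n,n}\MGL_{(\ell)}\to
\Omega^\infty\Sigma^{2n,n}\mathrm{BPGL}\langle m\rangle$ has a section.
\item If $E$ is an oriented commutative ring spectrum over $k$, the monoid
homomorphisms $\Msix\to E$ are in bijection with the cubical structures on the
formal group of $E$.
\end{enumerate}
\end{thm}

Precise formulations are given in \ref{Wilson}, \ref{Splitting} and
\ref{Universality}. The closest earlier work is that of Bachmann and Hopkins
\cite{BH}, who determine the motives of the Eilenberg--Mac Lane spaces at the
characteristic. They refer there to separate work on Wilson spaces in
characteristic zero, and we claim no priority for part (1) in that case. As far
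as we know, part (1) in positive characteristic and parts (2) and (3) are new.
The preprint \cite{BH} is needed only at the characteristic. Without it the same
proofs work after inverting the exponential characteristic.

Part (1) comes from two opposite bounds on weights, in the spirit of Bondarko's
weight structures \cite{B}. Eilenberg--Mac Lane spaces give one bound. The moduli
description of $W_n$ due to Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{E2}
gives the other. In positive characteristic the resulting lattice is identified
by specializing cohomology classes from $\Q$. The other two parts follow by
comparing a motivic resolution with a topological one.

\subsection{Preliminaries}

Write $\SH(k)$ for the motivic stable homotopy category and $\Omega^\infty$ for
the infinite $\Pro^1$-loop space functor. Colimits, and modules over $\MGL$ and
$\HZ$, are formed in the underlying $\infty$-categories. A \emph{motive} is an
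$\HZ$-module. For a motivic space $X$ put $M(X)=\HZ\wedge\Sigma^\infty X_+$, and
let $\widetilde M(X)$ be the reduced motive if $X$ is pointed. For a complex $N$
of abelian groups put $N\{j\}=N\otimes\Sigma^{2j,j}\HZ$. Tensor products are
derived. The letter $\Lambda$ denotes a prime field of coefficients.

Connectivity refers to the homotopy $t$-structure. Thus $\Z\{j\}$ is
$j$-connective, $\pi_{a,b}$ of an $r$-connective object vanishes for $a-b<r$, and
an object which is $r$-connective for all $r$ is zero. The effective covers $f_j$
and the slices $s_j$ commute with colimits. For smooth $U$ one has
\begin{equation}\label{vanish}
H^{2j+a,j}(U,A)=0\qquad(a>0)
\end{equation}
with any coefficient group $A$.

Let $L=\Z[a_1,a_2,\dots]$ be the Lazard ring, with $a_i$ of weight $i$. The
following is the Hopkins--Morel isomorphism together with its consequences. The
isomorphism is proved in \cite{H} away from the characteristic and in \cite{BH}
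in general. The consequences are drawn in \cite{S1} and \cite{H}.

\begin{thm}\label{HM}
One has $\MGL/(a_1,a_2,\dots)\simeq\HZ$ and $s_r\MGL\simeq L_r\{r\}$. The module
$f_r\MGL$ is the colimit of the modules $\Sigma^{2|\alpha|,|\alpha|}\MGL$ over the
divisibility poset of monomials $\alpha$ in the $a_i$ of weight
$|\alpha|\ge r$. In particular it is $r$-connective. Moreover
$\pi_{2*,*}\MGL=L$, and $\pi_{2j-a,j}\MGL=0$ for $a>0$.
\end{thm}

Let $\mathcal F^n(A)$ be the space of finite quasi-smooth derived schemes of
virtual relative dimension $-n$ over a ring $A$.

\begin{thm}[{\cite[\S3.5]{E1}, \cite[\S3.4]{E2}}]\label{loops}
Over a perfect field, $\Omega^\infty$ preserves sifted colimits of very effective
spectra. Over any base there is a map
$\mathcal F^n\to\Omega^\infty\Sigma^{2n,n}\MGL$, compatible with base change. For
$n\ge1$ it is a motivic equivalence over every perfect field.
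\end{thm}

The next statement collects what we need about Eilenberg--Mac Lane spaces.

\begin{thm}\label{EM}
Let $k$ be perfect, $n\ge1$ and $K_n=\Omega^\infty\Sigma^{2n,n}\HZ$.
\begin{enumerate}
\item $M(K_n)\otimes\Lambda$ lies in the subcategory generated under colimits by
the $\Lambda\{j\}$, $j\ge0$.
\item $\Hom(\Z\{j\},M(K_n)[1])=0$ for all $j$.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $\ell$ is invertible in $k$. By \cite[\S3]{V}, extended to
positive characteristic in \cite{HKO}, one has
\[ M(K_n)_{(\ell)}\simeq\bigoplus_{d\ge0}M^c(\Sym^d\Aff^n)_{(\ell)}, \]
and with coefficients in $\F_\ell$ or $\Q$ this is a sum of motives
$\Lambda\{j\}[a]$ with $j,a\ge0$. The group in (2), localized at $\ell$, is a sum
of higher Chow groups of negative degree \cite{K}, so it vanishes.

Let $p=\operatorname{char}k>0$. The main theorem of \cite{BH} says that
$(K_n)_{(p)}$ is the $n$-th extended power of $(K_1)_{(p)}=\Pro^\infty_{(p)}$ in
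the category of normed monoids. Let $\mathcal T$ be the closure under sifted
colimits of the sums of motives $\Z_{(p)}\{j\}$, $j\ge0$. Motivic extended powers
preserve $\mathcal T$. Indeed, they commute with sifted colimits, and they
preserve such sums by the Thom isomorphism, because the \'etale classifying
spaces of symmetric groups are $\Z_{(p)}$-acyclic in characteristic $p$. As in
\cite{BH}, resolve $\Pro^\infty_{(p)}$ by iterating the free normed monoid
functor $T$. This functor commutes with extended powers, and $M(TX)$ is the sum
of the extended powers of $\widetilde M(X)$. Hence $M(K_n)_{(p)}\in\mathcal T$.
This gives (1) at $p$, and (2) follows from (\ref{vanish}).
\end{proof}

\subsection{Oriented ring spectra and cubical structures}

A \emph{commutative ring spectrum} is a commutative monoid in $\SH(k)$. By the
universality theorem of Panin, Pimenov and R\"ondigs \cite{PPR}, orientations of
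such an $E$ correspond bijectively to monoid homomorphisms $\MGL\to E$. An
orientation gives a formal group law $F$ over $E^{2*,*}(k)$, which is thereby a
graded $L$-algebra.

\begin{example}\label{chern}
Orient $\bigoplus_j(L_j\otimes\Q)\{j\}$ by the exponential of the universal
formal group law. The corresponding homomorphism $ch$ out of $\MGL$ is the
Chern--Dold character. It is defined over $\Z$, it is $L$-linear, and it is a
rational equivalence; see \cite{NSO}.
\end{example}

\begin{defn}
A \emph{cubical structure} on $F$ is a symmetric power series
$u\in E^{2*,*}(k)[[x,y,z]]$, homogeneous of degree zero for variables of bidegree
$(2,1)$, such that $u(0,0,0)=1$ and
\[ u(y,z,w)\,u(x,y+_Fz,w)=u(x+_Fy,z,w)\,u(x,y,w). \]
The same definition applies over any graded $L$-algebra.
\end{defn}

\begin{rem}
Let $I$ be the ideal sheaf of the zero section of the formal group. The
coordinate trivializes $I$, and so identifies these series with the cubical
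structures on $I$ in the coordinate free sense of \cite{AHS}.
\end{rem}

Choose $a_2,a_3,\dots$ in the kernel of the Todd genus $L\to\Z[\beta]$. Then
$\kgl=\MGL/(a_2,a_3,\dots)$ is the effective cover of the algebraic $K$-theory
spectrum \cite{S1}. Put
\[ \Bsix=\Omega^\infty\Sigma^{6,3}\kgl. \]
This is the fibre of $c_2\colon\mathrm{BSL}\to K_2$. Multiplication by $\beta^3$
is an infinite loop map from $\Bsix$ to the rank zero part of $K$-theory. Let
$\Msix$ be its motivic Thom spectrum. It is a commutative ring spectrum, and there
is a Thom isomorphism of $\MGL$-algebras \cite[\S16]{BHo}
\begin{equation}\label{thom}
\MGL\wedge\Msix\simeq\MGL\wedge\Sigma^\infty\Bsix_+ .
\end{equation}
The product of the three first Chern classes in $\kgl^{6,3}((\Pro^\infty)^3)$ is
a map $\rho\colon(\Pro^\infty)^3\to\Bsix$. Let $\xi$ be the underlying virtual
bundle of $\rho$.

We use the following results from topology.

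\begin{thm}\label{top}
\begin{enumerate}
\item {\rm(\cite{W})} Each component of $\Omega^\infty\Sigma^{2n}\MU$ has free
homology of finite type, concentrated in even degrees. The same holds
$\ell$-locally for $\Omega^\infty\Sigma^{2n}\mathrm{BP}\langle m\rangle$ if
$1\le n\le1+\ell+\dots+\ell^m$.
\item {\rm(\cite{RW})} For $n\ge1$, $H_*(\Omega^\infty\Sigma^{2n}\MU;\Z)$ is
spanned by classes coming from products of projective spaces.
\item {\rm(\cite{AHS})} The homology of $\BUsix$ is free, of finite type and
even. The topological analogue of $\rho$ makes $\MU_*\BUsix$ the universal graded
$L$-algebra with a cubical structure.
\end{enumerate}
\end{thm}

\section{Infinite loop spaces of algebraic cobordism}

The constructions above commute with essentially smooth base change. So until
\ref{last} we take $k$ to be a prime field. For an effective motive $M$ put
\[ N_j(M)=\mathrm{RHom}(\Z\{j\},s_jM). \]
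This is a complex of abelian groups, and the functor $N_j$ preserves colimits.
For a space $X$ write $N_j(X)=N_j(M(X))$.

\begin{defn}
An effective motive $M$ is \emph{$r$-admissible} if $f_rM$ is $r$-connective and,
for all $j<r$, the complex $N_j(M)$ is connective and $N_j(M)\{j\}\to s_jM$ is an
equivalence. It is \emph{admissible} if it is $r$-admissible for all $r$.
\end{defn}

The $r$-admissible motives are closed under colimits, retracts and extensions.
They are exactly the finite iterated extensions of motives of two kinds: those
which are both $r$-effective and $r$-connective, and the motives $N\{j\}$ with $N$
connective and $j\ge0$. So they are also closed under tensor products.

\begin{lem}\label{pure}
Let $M$ be admissible. Then $H_0N_j(M)=\Hom(\Z\{j\},M)$. Let $R$ be $\Z$ or
$\Z_{(\ell)}$. If every $N_j(M)\otimes R$ is a free $R$-module placed in degree
zero, then $M\otimes R\simeq\bigoplus_j(N_j(M)\otimes R)\{j\}$.
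\end{lem}

\begin{proof}
We have $\Hom(\Z\{j\},M)=\Hom(\Z\{j\},f_jM)$. Since $f_{j+1}M$ is
$(j+1)$-connective, its groups $\pi_{2j,j}$ and $\pi_{2j-1,j}$ vanish. This proves
the first assertion. A choice of bases now gives a map from the direct sum to
$M\otimes R$ which is an equivalence on slices. Its cone $C$ equals $f_rC$, and so
is $r$-connective, for every $r$.
\end{proof}

\begin{lem}\label{EMadm}
For $n\ge1$ the motive $M=M(K_n)$ is admissible.
\end{lem}

\begin{proof}
By \ref{EM}(1), $M\otimes\Lambda$ is admissible for every $\Lambda$. Hence
$N_j(M)\{j\}\to s_jM$ is an equivalence. The universal coefficient sequences show
that $N_j(M)$ is $(-1)$-connective and that $f_jM$ is $(j-1)$-connective. In the
exact sequence
\[ \Hom(\Z\{j\},f_jM[1])\to H_{-1}N_j(M)\to\Hom(\Z\{j\},f_{j+1}M[2]) \]
the first group vanishes by \ref{EM}(2), and the last because $f_{j+1}M$ is
$j$-connective. So $N_j(M)$ is connective. Finally $f_rM$ is an extension of the
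$r$-connective motives $s_rM$ and $f_{r+1}M$.
\end{proof}

\subsection{A smooth model}

Fix $n\ge1$ and a prime $p$, and put $O=\Z_{(p)}$. We regard
$\mathcal F=\mathcal F^n$ as a functor on all $O$-algebras. It commutes with
filtered colimits.

It also takes a fibre product $A_0\times_{A_{01}}A_1$, with $A_1\to A_{01}$
surjective, to a fibre product. Indeed, connective modules glue along such
squares, and so do animated algebras. Perfectness and bounds on Tor-amplitude can
be tested on the two pieces; see \cite[16.2.0.2, 16.2.3.1]{SAG}. It remains to
recall that an animated algebra is finite and quasi-smooth exactly when it is
perfect as a module and its cotangent complex is perfect of Tor-amplitude
$[0,1]$.

\begin{lem}\label{chart}
Every $Z\in\mathcal F(A)$ is the pull-back of some $Z_U\in\mathcal F(U)$, where
$U$ is affine and both $U$ and $Z_U$ are smooth over $O$.
\end{lem}

\begin{proof}
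We may assume $A$ of finite type. Embed $Z$ in $\Aff^N_A$. The conormal bundle has
rank $N+n$. It is the pull-back of the tautological bundle $\gamma$ on a scheme
$G$ of idempotent matrices of that rank, and $G$ is smooth and affine over $O$.
Put $P=\Aff^N\times G$ and $\mathcal E=\gamma\oplus\Omega_G$, a bundle of rank
$\dim(P/O)+n$. As $Z$ is affine, its conormal bundle in $P_A$ is isomorphic to
$\mathcal E|_Z$.

Lift this isomorphism to a map from $\mathcal E$ to the fibre of
$\mathcal O_{P_A}\to\mathcal O_Z$. We obtain a section $\varphi$ of
$\mathcal E^\vee$ over $P_A$ and a closed immersion of $Z$ into the derived zero
locus of $\varphi$. Its cotangent complex is zero, so $Z$ is open and closed in
that locus.

Write $\varphi=\sum c_ie_i$ with $c_i\in A$, where the $e_i$ are finitely many
sections generating $\mathcal E^\vee$ over $P$. Choose a surjection $B\to A$ from a
polynomial $O$-algebra, some of whose variables $t_i$ map to the $c_i$. The zero
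locus $\mathcal Z$ of $\sum t_ie_i$ in $P_B$ is a vector bundle over $P$ of the
expected dimension. So it is smooth over $O$, and its derived pull-back to $A$ is
the zero locus of $\varphi$. By Zariski's main theorem, the open and closed finite
part $Z$ of that pull-back extends to an open and closed finite part of
$\mathcal Z$ over the henselization of $B$ along $\Spec(A)$. The extension is
defined over an affine \'etale neighbourhood $U$ of $\Spec(A)$.
\end{proof}

\begin{thm}\label{model}
There is a sequence $U_0\to U_1\to\cdots$ of smooth affine $O$-schemes over
$\mathcal F$, each as in Lemma \ref{chart}, with the following property. If
$\mathcal U=\colim U_i$, then $\mathcal U_k\to W_n$ is a motivic equivalence for
both $k=\Q$ and $k=\F_p$.
\end{thm}

\begin{proof}
We use the lifting criterion for $\Aff^1$-equivalences employed in \cite{E1,E2}.
Let $\Delta^m$ be the algebraic simplex. A lifting problem for $U\to\mathcal F$
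consists of an affine $O$-scheme $V$ of finite type, an integer $m\ge0$, and a
component of the space
\[ U(\partial\Delta^m_V)\times_{\mathcal F(\partial\Delta^m_V)}
   \mathcal F(\Delta^m_V). \]
By the gluing property such a problem gives a point of $\mathcal F$ over the ring
\[ \mathcal O(U)\times_{\mathcal O(\partial\Delta^m_V)}\mathcal O(\Delta^m_V). \]
Lemma \ref{chart}, applied to that point, gives a factorization
$U\to U'\to\mathcal F$ such that the problem has a solution in $U'$.

Over a countable ring, $\mathcal F$ has countably many components and countable
homotopy groups. So each $U$ poses only countably many problems. Starting from
$U_0=\emptyset$ and enumerating diagonally, we obtain a sequence in which every
problem is eventually solved.

By gluing, the values of $\mathcal U$ and $\mathcal F$ on $\partial\Delta^m_V$ are
the matching objects of the simplicial spaces $\mathcal U(\Delta^\bullet_V)$ and
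$\mathcal F(\Delta^\bullet_V)$. The map between these simplicial spaces is
therefore a trivial Kan fibration, and induces an equivalence of realizations
\cite[A.5.3.1]{SAG}. This applies to every smooth affine $V$ over $\Q$ or $\F_p$.
Thus $\mathcal U_k\to\mathcal F_k$ is a motivic equivalence, and Theorem
\ref{loops} finishes the proof.
\end{proof}

\begin{cor}\label{effective}
For $n\ge1$ the motive $\widetilde M(W_n)$ is $n$-effective and $n$-connective.
\end{cor}

\begin{proof}
Let $U=(U_i)_k$ and let $U^\circ$ be the complement of the image of $Z_U$. That
image has codimension at least $n$. Stratifying it and using homotopy purity, we
see that $\widetilde M(U/U^\circ)$ is $n$-effective and $n$-connective. The family
is empty over $U^\circ$, so $M(U)\to\widetilde M(W_n)$ factors through this
motive. Homotopy sheaves and slices commute with filtered colimits. Hence the
homotopy sheaves and the slices of $\widetilde M(W_n)$ vanish in degrees below
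$n$.
\end{proof}

\subsection{The motives of the spaces $W_n$}

By a \emph{positive free module} we mean a sum $P$ of modules
$\Sigma^{2m,m}\MGL$ with $m\ge1$, in which each $m$ occurs finitely often. Then
$\Omega^\infty P$ is a filtered colimit of finite products of spaces $W_m$. Let
$P^\tp$ be the corresponding free $\MU$-module.

The Dold--Kan correspondence \cite[1.2.4.1]{HA} turns a filtered module with
graded pieces $\Sigma^sP_s$, $s\ge0$, into a simplicial module with the same
colimit. Its terms are finite sums of the $P_s$, and its normalized complex in the
homotopy category is $P_*$. For a quotient of $\MGL$ by some of the $a_i$, the
product of the two-step filtrations on the modules $\MGL/a_i$ gives the Koszul
complex in this way.

\begin{clm}\label{Wadm}
For $n\ge1$ the motive $M(W_n)$ is admissible.
\end{clm}

\begin{proof}
Fix $r\ge1$. We prove $r$-admissibility by descending induction on $n$. For
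$n\ge r$ it follows from Corollary \ref{effective}.

Let $I$ be the fibre of $\Sigma^{2n,n}\MGL\to\Sigma^{2n,n}\HZ$. By Theorem
\ref{HM} and the Koszul filtration, $I$ is the realization of positive free
modules whose generators have weight greater than $n$. Put $A=M(\Omega^\infty I)$.
This is an augmented commutative algebra; let $J$ be its augmentation ideal. By
Theorem \ref{loops} and the inductive hypothesis, $A$ and $J$ are $r$-admissible.
By Corollary \ref{effective}, $J$ is $1$-effective and $1$-connective.

The spectrum $\Sigma^{2n,n}\HZ$ is the bar construction for the action of $I$ on
$\Sigma^{2n,n}\MGL$ by translation. So Theorem \ref{loops} gives
$X\otimes_A\Z\simeq M(K_n)$, where $X=M(W_n)$. Put
$X_i=X\otimes_AJ\otimes_A\dots\otimes_AJ$, with $i$ factors $J$. There are cofibre
sequences
\[ X_{i+1}\to X_i\to M(K_n)\otimes(J\otimes_A\Z)^{\otimes i}. \]
The third term is $r$-admissible, by Lemma \ref{EMadm} and the bar construction
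for $J\otimes_A\Z$. The bar construction also shows that $X_r$ is $r$-effective
and $r$-connective. Hence $X=X_0$ is $r$-admissible.
\end{proof}

\begin{clm}\label{flat}
For $n\ge1$ each $N_j(W_n)$ is a torsion free group placed in degree zero.
\end{clm}

\begin{proof}
The complex $N_j(W_n)$ is connective. So it suffices to prove that $H_aN_j(M)=0$
for $a>0$, where $M=M(W_n)\otimes\Lambda$ and $\Lambda$ is any prime field.
Suppose that $j$ is the least weight in which this fails, say in degree $a$.

For $i<j$ the slice $s_iM$ is a sum of copies of $\Lambda\{i\}$. The motive
$(f_{i+1}M/f_{j+1}M)[1]$ is a finite extension of sums of motives
$\Lambda\{i'\}[b]$ with $b>0$. By (\ref{vanish}), every $\Lambda$-linear map from
the former to the latter is zero. It follows that $s_jM$ splits off $M/f_{j+1}M$.
Hence there is a $\Lambda$-linear map $M\to\Lambda\{j\}[a]$ which is nonzero on
$H_aN_j$.

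By (\ref{vanish}) again, this map vanishes on each $M((U_i)_k)\otimes\Lambda$. But
Theorem \ref{model} gives
$H_aN_j(M)=\colim_iH_aN_j\bigl(M((U_i)_k)\otimes\Lambda\bigr)$.
This is a contradiction.
\end{proof}

It remains to identify these groups. Let $P$ be a positive free module and put
$\mathsf P=\pi_{2*,*}P\otimes\Q$. Through $ch$, a linear form on $\mathsf P_j$
gives a class in $H^{2j,j}(\Omega^\infty P,\Q)$. We call polynomials in these
classes \emph{tautological}. Let $S(P)$ be the graded dual of
$\Sym(\mathsf P^\vee)$. Pairing with tautological classes gives isomorphisms
\begin{equation}\label{rational}
N_*(\Omega^\infty P)\otimes\Q\;\cong\;S(P)\;\cong\;
H_{2*}(\Omega^\infty P^\tp;\Q),
\end{equation}
natural for $L$-linear maps of $\pi_{2*,*}P$.

To see the first one, note that $ch$ identifies the rationalization of
$\Omega^\infty P$ with a weak product of spaces $(K_j)_\Q$. The powers of the
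fundamental class give $M(K_j)\otimes\Q\simeq\bigoplus_i\Q\{ij\}$. This is known
from \cite{V}. It also follows from the projective bundle theorem, since the Chern
character identifies $\mathrm{BGL}_\Q$ with the product of the $(K_j)_\Q$. The
second isomorphism in (\ref{rational}) is classical.

\begin{thm}\label{Wilson}
Let $P$ be a positive free module. The isomorphism (\ref{rational}) identifies
$N_j(\Omega^\infty P)$ with $H_{2j}(\Omega^\infty P^\tp;\Z)$, and
\[ M(\Omega^\infty P)\simeq\bigoplus_jH_{2j}(\Omega^\infty P^\tp;\Z)\{j\}. \]
The identification is natural in $P$. It is compatible with maps from products of
projective spaces.
\end{thm}

\begin{proof}
Let $X$ be a product of projective spaces. The projective bundle theorem
identifies $P^{0,0}(X)$ with $(P^\tp)^0(X(\C))$, and $ch$ is given on both by the
same formula. So an element of this group induces the same map from the homology of
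$X$ to $S(P)$ in the two settings. Thus the last two assertions follow from the
first.

By the K\"unneth formula we may take $P=\Sigma^{2n,n}\MGL$. Put $N=N_j(W_n)$ and
$H=H_{2j}(\Omega^\infty\Sigma^{2n}\MU;\Z)$. By Claim \ref{flat} and Theorem
\ref{top}(1), both are subgroups of $S(P)_j$, and $H$ is a lattice. The preceding
paragraph and Theorem \ref{top}(2) show that $H\subset N$. By Lemma \ref{pure} it
remains to prove that $N\subset H$.

Let $k=\Q$. By Lemma \ref{pure}, an element of $N$ is a map $\Z\{j\}\to M(W_n)$. It
factors through $M(U)$ for some $U=(U_i)_\Q$. Complex realization gives a class in
$H_{2j}(U(\C);\Z)$ and a map $U(\C)\to\Omega^\infty\Sigma^{2n}\MU$. The image of
this class has the same tautological numbers as the given element. Hence
$N\subset H$, and the Theorem holds over $\Q$.

Let $k=\F_p$. Let $\eta$ and $s$ be the inclusions of the generic and the closed
point of $\Spec(O)$. By \cite{S2} one has $s^*\HZ\simeq\HZ$ and
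$s^!\HZ\simeq\Sigma^{-2,-1}\HZ$. Multiplication by $p\in H^{1,1}(\Q,\Z)$, followed
by the boundary map, gives a specialization map of $\HZ$-modules over $O$,
\[ sp\colon\eta_*\HZ\to s_*\HZ . \]
We choose its sign so that $sp(1)=1$. It induces maps
$H^{2j,j}(\mathcal U_\Q)\to H^{2j,j}(\mathcal U_{\F_p})$, with integral and with
rational coefficients. They send the generic restriction of a class on
$\mathcal U$ to its special restriction.

Take $\lambda\in\Hom(H,\Z)$. By the case $k=\Q$ we have
$H^{2j,j}(\mathcal U_\Q,A)=\Hom(H,A)$ for $A=\Z$ and $A=\Q$. So $\lambda$ is an
integral class $c$ on $\mathcal U_\Q$, and $c$ is rationally equal to the
tautological class $t_\lambda$ given by $\lambda\otimes\Q$. Tautological classes
are defined on $\mathcal U$ over $O$. Hence the integral class $sp(c)$ is
rationally equal to $t_\lambda$ on $\mathcal U_{\F_p}\simeq W_n$. Pairing $sp(c)$
with $N=\Hom(\Z\{j\},M(W_n))$ shows that $\lambda\otimes\Q$ takes integer values on
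$N$. This holds for every $\lambda$, so $N\subset H$.
\end{proof}

\subsection{The splitting theorem}

Let $R$ be $\Z$ or $\Z_{(\ell)}$, and write $\MGL_R$, $\MU_R$ and $L_R$ for the
localizations. Localizing a connected infinite loop space does not change its
motive with coefficients in $R$. So Theorem \ref{Wilson} holds with coefficients in
$R$ for positive free $\MGL_R$-modules, naturally for $L_R$-linear maps.

\begin{defn}
A \emph{resolved pair} $(E,E^\tp)$ consists of the realizations of a simplicial
$\MGL_R$-module $P_\bullet$ and a simplicial $\MU_R$-module $P_\bullet^\tp$, both
termwise positive free. We require an isomorphism of simplicial $L_R$-modules
$\pi_{2*,*}P_\bullet\cong\pi_{2*}P^\tp_\bullet$, and that this simplicial module
have no homotopy in positive degrees.
\end{defn}

\begin{example}\label{pairs}
\begin{itemize}
\item Let $n\ge1$. The quotients of $\Sigma^{2n,n}\MGL_R$ and $\Sigma^{2n}\MU_R$ by
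part of a system of polynomial generators of $L_R$ form a resolved pair, by the
Koszul filtration. Here $P_0=\Sigma^{2n,n}\MGL_R$. This covers $\Sigma^{2n,n}\kgl$
and $\Sigma^{2n,n}\mathrm{BPGL}\langle m\rangle$.
\item Let $n\le0$. Then $\Sigma^{2n,n}f_{1-n}\MGL$ and the connected cover of
$\Sigma^{2n}\MU$ form a resolved pair. Take the simplicial replacement of the
diagram in Theorem \ref{HM}, and of the same diagram for $\MU$. The resulting
simplicial $L$-module splits according to monomials. The part belonging to
$\alpha$ is the chain complex of a poset with an extreme element, namely $\alpha$.
So it resolves the ideal $L_{\ge1-n}$.
\end{itemize}
\end{example}

\begin{thm}\label{Splitting}
Let $(E,E^\tp)$ be a resolved pair, $Y=\Omega^\infty E$ and
$Y^\tp=\Omega^\infty E^\tp$. Suppose that $H_*(Y^\tp;R)$ is free and even. Then:
\begin{enumerate}
\item $M(Y)\otimes R\simeq\bigoplus_jH_{2j}(Y^\tp;R)\{j\}$, compatibly with the
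maps from $\Omega^\infty P_0$ and $\Omega^\infty P_0^\tp$ on homology;
\item $\MGL_R\wedge\Sigma^\infty Y_+$ is a sum of modules $\Sigma^{2j,j}\MGL_R$, on
generators lifting a basis in {\rm(1)};
\item the map $\Omega^\infty P_0\to Y$ has a section.
\end{enumerate}
\end{thm}

\begin{proof}
Put $X_s=\Omega^\infty P_s^\tp$. By Theorem \ref{loops}, $M(Y)\otimes R$ is the
realization of $M(\Omega^\infty P_\bullet)\otimes R$. So it is admissible. By
Theorem \ref{Wilson}, $N_j(Y)\otimes R$ is the chain complex of the simplicial
abelian group $H_{2j}(X_\bullet;R)$. In view of Lemma \ref{pure}, part (1) will
follow once we show that the augmented complex
\begin{equation}\label{exact}
\cdots\to H_*(X_1;R)\to H_*(X_0;R)\to H_*(Y^\tp;R)\to0
\end{equation}
is exact.

Let $\mathcal C$ be the full subcategory of the homotopy category of spaces on
$Y^\tp$ and the $X_s$. For $T\in\mathcal C$ the module
$\MU_R\wedge\Sigma^\infty T_+$ is free on even generators. So
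$[T,\Omega^\infty Q]$ is a product of even homotopy groups of $Q$, naturally in
the $\MU_R$-module $Q$. Since $\pi_*P^\tp_\bullet$ resolves $\pi_*E^\tp$, the
simplicial set $[T,X_\bullet]$ is weakly equivalent to the set $[T,Y^\tp]$. Hence
\[ \cdots\to\Z[-,X_1]\to\Z[-,X_0]\to\Z[-,Y^\tp]\to0 \]
is an exact complex of presheaves of abelian groups on $\mathcal C$. All its terms
are projective, the last one because $Y^\tp\in\mathcal C$. So it is contractible.
By the Yoneda lemma, a contraction is given by integral linear combinations of maps
in $\mathcal C$. Applying homology to these maps gives a contraction of
(\ref{exact}). This proves (1).

The group $\pi_{2j-1,j}(s_r\MGL_R\wedge Y_+)$ vanishes for all $r$, by (1) and
(\ref{vanish}). The group $\pi_{2j-1,j}(f_r\MGL_R\wedge Y_+)$ vanishes for $r\ge j$
by connectivity. It therefore vanishes for $r=1$, and a basis in (1) lifts to
$\pi_{2*,*}(\MGL_R\wedge Y_+)$. Let $C$ be the cone of the resulting map from a
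free module. It is connective and $\HZ\wedge_{\MGL}C=0$. Thus
$s_r\MGL\wedge_{\MGL}C=0$ for all $r$. So $C\simeq f_r\MGL\wedge_{\MGL}C$ is
$r$-connective for every $r$. This proves (2).

Let $I$ be the fibre of $P_0\to E$. It has an exhaustive filtration whose graded
pieces are non-negative suspensions of retracts of free modules. So
$\pi_{2j-1,j}I=0$ for all $j$, by Theorem \ref{HM}. The obstruction to lifting the
counit $\Sigma^\infty Y_+\to E$ to $P_0$ lies in $[\Sigma^\infty Y_+,\Sigma I]$. By
(2) this is a product of such groups. A lift is the section required in (3).
\end{proof}

\begin{cor}
Parts {\rm(1)} and {\rm(2)} of Theorem \ref{intro} hold. The integral motive of
$\Bsix$ is pure Tate.
\end{cor}

\begin{proof}
Part (1) for $n\ge1$ is Theorem \ref{Wilson}. For $n\le0$ we have
$W_n=\Omega^\infty\Sigma^{2n,n}f_{-n}\MGL$. The projection to the lowest slice maps
this group object to the constant sheaf $L_{-n}$, surjectively on $k$-points. Hence
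\[ W_n\simeq L_{-n}\times\Omega^\infty\Sigma^{2n,n}f_{1-n}\MGL . \]
All remaining assertions now follow from Theorem \ref{Splitting}, applied to the
pairs of Example \ref{pairs}. Its hypothesis holds by Theorem \ref{top}.
\end{proof}

\subsection{A universality theorem for the spectrum $\Msix$}\label{last}

Let $k$ again be an arbitrary field. The map $\rho$ induces a map from the Thom
spectrum of $\xi$ to $\Msix$. So a morphism $\varphi\colon\Msix\to E$ to an
oriented commutative ring spectrum restricts to a class on that Thom spectrum. By
the Thom isomorphism this class is $u_\varphi\cdot th(\xi)$ for a unique
$u_\varphi\in E^{0,0}((\Pro^\infty)^3)$.

\begin{thm}[Universality Theorem]\label{Universality}
Let $E$ be an oriented commutative ring spectrum over a field $k$, with formal
group law $F$. The assignment $\varphi\mapsto u_\varphi$ is a bijection from the
set of monoid homomorphisms $\Msix\to E$ in $\SH(k)$ to the set of cubical
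structures on $F$.
\end{thm}

\begin{proof}
Put $B=\pi_{2*,*}(\MGL\wedge\Sigma^\infty\Bsix_+)$, a commutative graded
$L$-algebra. By (\ref{thom}) and Theorem \ref{Splitting}(2), the module
$\MGL\wedge\Msix$ is free on generators of bidegrees $(2j,j)$. The same then holds
for $\MGL\wedge\Msix\wedge\Msix$. The orientation makes $E$ an $\MGL$-algebra in
$\SH(k)$. We obtain bijections with graded homomorphisms,
\begin{align*}
[\Msix,E]&=\Hom_L(B,\pi_{2*,*}E),\\
[\Msix\wedge\Msix,E]&=\Hom_L(B\otimes_LB,\pi_{2*,*}E).
\end{align*}
Hence monoid homomorphisms $\varphi$ correspond to graded $L$-algebra
homomorphisms $B\to\pi_{2*,*}E$.

The map $\rho$ defines a class of bidegree $(0,0)$ on $(\Pro^\infty)^3$ in the
theory represented by $\MGL\wedge\Sigma^\infty\Bsix_+$. This class is a power
series $u\in B[[x,y,z]]$. By naturality of the Thom isomorphism, the homomorphism
corresponding to $\varphi$ sends $u$ to $u_\varphi$. It remains to show that $u$
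is the universal cubical structure.

Sums of maps to $\Bsix$ go to products of the associated power series. The formal
group law of $\kgl$ is $x+y-\beta xy$, and in $\kgl^{6,3}((\Pro^\infty)^4)$ one
has
\[ yzw+x(y+z-\beta yz)w=(x+y-\beta xy)zw+xyw . \]
Also $\rho$ is symmetric and pointed. Thus $u$ is a cubical structure. By Theorem
\ref{top}(3) it is classified by a homomorphism of graded $L$-algebras
$\theta\colon\MU_{2*}\BUsix\to B$.

Both algebras are free $L$-modules in non-negative weights. So it suffices to prove
that $\theta$ is bijective modulo the augmentation ideal of $L$. Its reduction is a
ring homomorphism
\[ \bar\theta\colon H_{2*}(\BUsix;\Z)\to N_*(\Bsix) \]
which matches the classes coming from $(\Pro^\infty)^3$ through $\rho$ on the two
sides. These classes generate the source as a ring, since they are the
coefficients of a universal cubical structure.

Theorem \ref{Splitting}(1) gives an isomorphism between the same two rings. It is
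multiplicative, because it identifies them as quotient rings of
$H_{2*}(\Omega^\infty\Sigma^6\MU;\Z)=N_*(W_3)$. The map $\rho$ lifts to $W_3$ as
the class $xyz\in\MGL^{6,3}((\Pro^\infty)^3)$. By the last assertion of Theorem
\ref{Wilson}, this isomorphism also matches the classes coming from $\rho$. It
therefore equals $\bar\theta$, and the proof is complete.
\end{proof}

\begin{cor}
Suppose that the formal group of $E$ is identified with the formal group of a
Weierstrass curve whose coefficients are homogeneous elements of $\pi_{2*,*}E$ of
the usual weights. Then there is a unique monoid homomorphism
\[ \sigma\colon\Msix\to E \]
whose cubical structure is the one given by the theorem of the cube.
\end{cor}

\begin{proof}
By \cite[Appendix B]{AHS}, the ideal sheaf of the origin of a Weierstrass curve
has a canonical cubical structure, compatible with base change and with
isomorphisms. Compatibility with the rescaling of coordinates shows that its
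restriction to the formal group is homogeneous. Apply Theorem \ref{Universality}.
\end{proof}

\begin{thebibliography}{EHK+2}

\bibitem[AHS]{AHS} M.~Ando, M.~Hopkins, N.~Strickland, \emph{Elliptic spectra, the
Witten genus and the theorem of the cube}, Invent. Math. 146 (2001).

\bibitem[BH]{BH} T.~Bachmann, M.~Hopkins, \emph{Motivic Eilenberg--Mac Lane spaces
at the characteristic}, arXiv:2611.02320.

\bibitem[BHo]{BHo} T.~Bachmann, M.~Hoyois, \emph{Norms in motivic homotopy theory},
Ast\'erisque 425 (2021).

\bibitem[B]{B} M.~Bondarko, \emph{Weight structures vs.\ $t$-structures; weight
filtrations, spectral sequences, and complexes}, J. K-Theory 6 (2010).

\bibitem[EHK+1]{E1} E.~Elmanto, M.~Hoyois, A.~Khan, V.~Sosnilo, M.~Yakerson,
\emph{Motivic infinite loop spaces}, Camb. J. Math. 9 (2021).

\bibitem[EHK+2]{E2} E.~Elmanto, M.~Hoyois, A.~Khan, V.~Sosnilo, M.~Yakerson,
\emph{Modules over algebraic cobordism}, Forum Math. Pi 8 (2020).

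\bibitem[H]{H} M.~Hoyois, \emph{From algebraic cobordism to motivic cohomology},
J. Reine Angew. Math. 702 (2015).

\bibitem[HK\O]{HKO} M.~Hoyois, S.~Kelly, P.~A.~\O stv\ae r, \emph{The motivic
Steenrod algebra in positive characteristic}, J. Eur. Math. Soc. 19 (2017).

\bibitem[K]{K} S.~Kelly, \emph{Voevodsky motives and $l$dh-descent}, Ast\'erisque
391 (2017).

\bibitem[L1]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[L2]{SAG} J.~Lurie, \emph{Spectral Algebraic Geometry}, 2018.

\bibitem[NS\O]{NSO} N.~Naumann, M.~Spitzweck, P.~A.~\O stv\ae r, \emph{Motivic
Landweber exactness}, Doc. Math. 14 (2009).

\bibitem[PPR]{PPR} I.~Panin, K.~Pimenov, O.~R\"ondigs, \emph{A universality theorem
for Voevodsky's algebraic cobordism spectrum}, Homology Homotopy Appl. 10 (2008).

\bibitem[RW]{RW} D.~Ravenel, W.~S.~Wilson, \emph{The Hopf ring for complex
cobordism}, J. Pure Appl. Algebra 9 (1977).

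\bibitem[S1]{S1} M.~Spitzweck, \emph{Relations between slices and quotients of the
algebraic cobordism spectrum}, Homology Homotopy Appl. 12 (2010).

\bibitem[S2]{S2} M.~Spitzweck, \emph{A commutative $\Pro^1$-spectrum representing
motivic cohomology over Dedekind domains}, M\'em. Soc. Math. Fr. 157 (2018).

\bibitem[V]{V} V.~Voevodsky, \emph{Motivic Eilenberg--MacLane spaces}, Publ. Math.
IH\'ES 112 (2010).

\bibitem[W]{W} W.~S.~Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson
cohomology}, Part I, Comment. Math. Helv. 48 (1973); Part II, Amer. J. Math. 97
(1975).

\end{thebibliography}

\end{document}
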